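\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\spin}{\operatorname{spin}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\PP}{\mathcal{P}}

\title[Growth of Betti numbers]{The Exact Growth of Betti Numbers \\
of Congruence Hyperbolic Manifolds \\ of Odd Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
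\begin{abstract}
We determine the order of growth of the Betti numbers of closed arithmetic
hyperbolic $n$-manifolds of simplest type, for odd $n\geq 5$, in principal
congruence covers of squarefree level. In every degree $1\leq i\leq (n-3)/2$,
the $i$-th Betti number grows like the volume to the power $2i/n$. The proof
combines the theta correspondence and the doubling method with Arthur's
classification for quasi-split classical groups.
\end{abstract}
\maketitle

\section{\bf Introduction}

Fifty years ago, Millson \cite{Mi} showed that the standard arithmetic
hyperbolic manifolds have congruence covers with nonzero first Betti number.
He and Raghunathan \cite{MR} soon extended this to all degrees. Since then,
one has wanted to know how fast these Betti numbers grow with the level. We
begin by recalling this problem and the progress made on it.

\subsection{\bf Congruence hyperbolic manifolds.}
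Let $F\neq\Q$ be a totally real field with ring of adeles $\A$. Let $V$ be a
quadratic space over $F$ of dimension $m=n+1$, which has signature $(n,1)$ at
one real place $v_0$ and is positive definite at the others. Put $H=\OO(V)$
and let $K_\infty$ be a maximal compact subgroup of $H(F\otimes\R)$. For a
neat open compact subgroup $K\subset H(\A_f)$, the space
\[ Y(K)=H(F)\backslash H(\A)/K_\infty K \]
is a finite union of closed hyperbolic $n$-manifolds.

For an ideal $\n$ prime to a suitable finite set of places, let
$K(\n)\subset K$ be the principal congruence subgroup of level $\n$. We write
$Y(\n)=Y(K(\n))$, and denote by $N$ the norm of $\n$ and by $\nu$ its number
of prime factors. Then $Y(\n)$ has $O(4^\nu)$ components, and its volume is
$N^{n(n+1)/2+o(1)}$.

\subsection{\bf The problem of Sarnak and Xue.}
For $i\neq n/2$, the Betti number $b_i(Y(\n))$ is $o(\vol Y(\n))$. Sarnak and
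Xue \cite{SX} conjectured a general bound for automorphic multiplicities,
which in this case reads
\[ b_i(Y(\n))\leq \vol(Y(\n))^{\frac{2i}{n-1}+o(1)}
\qquad\text{for } i<\tfrac{n-1}{2}. \]
In the other direction, Xue \cite{X} bounded $b_1$ from below by a positive
power of the volume. The problem is to find the true exponent.

\subsection{\bf Theta lifts and low degrees.}
Cohomology classes of degree $i$ can be constructed by theta lifting from
$\Sp_{2i}$ or its double cover, as in the work of Kudla--Millson \cite{KM} and
J.-S.~Li \cite{L2}. Bergeron, Millson and M\oe glin \cite{BMM}, following work
of Bergeron--Clozel \cite{BC}, proved that these lifts account for all the
cohomology when $i<n/3$. Cossutta \cite{Co} and Cossutta--Marshall \cite{CM}
counted theta lifts in congruence towers. In particular, \cite{CM} obtains the
exponent $2i/n$ in $\p$-adic towers for degrees $i$ which are small compared
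with $n$.

The restriction $i<n/3$ has a definite cause. One recognizes a theta lift by a
pole of its standard $L$-function. In higher degrees, this pole may be
cancelled by the central zero of another $L$-function.

\subsection{\bf Endoscopy.}
For unitary groups, Marshall--Shin \cite{MS} and Dalal--Gerbelli-Gauthier
\cite{DG} have studied the growth of cohomology by sorting automorphic
representations according to the shapes of their Arthur parameters. We shall
borrow this point of view, but we shall not need endoscopic character
identities or a multiplicity formula for $H$.

\subsection{\bf The Main Results.}
Our purpose is to find the exponent in all degrees except the two middle ones,
when $n$ is odd.

\begin{Thm}[{\bf Growth of Betti numbers}]\label{T:main}
Let $n\geq5$ be odd and let $K$ be sufficiently small. There are a finite set
of places $S$ and a constant $C>1$ such that
\[ C^{-1-\nu}\cdot N^{i(n+1)}\ \leq\ b_i(Y(\n))\ \leq\ C^{1+\nu}\cdot N^{i(n+1)} \]
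for every squarefree ideal $\n$ prime to $S$ and every $1\leq i\leq(n-3)/2$.
In particular,
\[ b_i(Y(\n))=\vol(Y(\n))^{\frac{2i}{n}+o(1)}. \]
If $\n$ is prime, then $b_i(Y(\n))/\vol(Y(\n))^{2i/n}$ lies between two
positive constants.
\end{Thm}

Poincar\'e duality then gives the degrees $i\geq(n+3)/2$. Observe that the
exponent is strictly smaller than that of Sarnak and Xue.

The upper bound rests on a criterion which is valid beyond $i=n/3$. Every
automorphic representation $\pi$ of $H$ has an Arthur parameter
$\psi_\pi=\boxplus_k\tau_k[d_k]$ (see \S\ref{S:param}). Set
\[ b=n-2i\geq 3, \]
and call a summand $\tau_k[d_k]$ \emph{long} if $\dim\tau_k\geq2$ and
$d_k\geq b-1$. We say that $\pi$ is \emph{ordinary} if $\psi_\pi$ has no long
summand, or has just one and this is of the form $\tau[b-1]$ with
$\dim\tau=2$. Otherwise we say that $\pi$ is \emph{exceptional}.

\begin{Thm}[{\bf Theta lifting criterion}]\label{T:theta}
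Suppose that $\pi$ contributes to $H^i(Y(\n))$ and is ordinary. Then a twist
of $\pi$ by an automorphic quadratic character of $H$ has a nonzero global
theta lift to $\Sp_{2j}$ for some $j\leq i$.
\end{Thm}

To prove this, we play a pole of the local $L$-factor at $v_0$ against the
fact that the doubling $L$-function has only simple poles. The ordinary
representations are then counted on the symplectic side. For the exceptional
ones, we show that there are so few parameters that a crude local bound is
enough. The lower bound comes from the Rallis inner product formula.

Let us be explicit about the limits of these results. We do not treat even
$n$, the degrees $(n\pm1)/2$, or levels which are not squarefree. Moreover, we
use Arthur's classification \cite{A2} for quasi-split groups, and so depend on
the results on which it is built; these are discussed in \cite{AGIKMS}.

\section{\bf Notation and Preliminaries}

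In this section, we state the results from the literature which will be used.

\subsection{\bf Conventions.}
From now on, $m=n+1$ is even and $1\leq i\leq m/2-2$. Thus $b=m-2i-1$ is odd.
Let $\chi_V$ be the discriminant character of $V$, and fix a real place
$v_1\neq v_0$. The signatures show that
\begin{equation}\label{E:disc}
\chi_{V,v_0}\neq\chi_{V,v_1}.
\end{equation}
We fix a nontrivial additive character of $F\backslash\A$. The set $S$ contains
the real places, the places where $V$ or this character is ramified, and all
places of small residue characteristic (in terms of $m$). We assume that
$K=K_S\times\prod_{v\notin S}K_v$, where $K_v$ is the stabilizer of a self-dual
lattice. For a prime $\p\notin S$ of norm $q=q_\p$, the kernel of
$K_\p\to\OO_m(\F_q)$ is denoted by $K_\p^+$.

We write
\[ X\ll Y \quad\text{if}\quad X\leq C^{1+\nu}\cdot Y \]
with $C$ independent of $\n$. For instance, the number of quadratic Hecke
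characters unramified outside $S$ and $\n$ is $\ll1$. The symbol $O(\cdot)$
has its usual meaning, with constants independent of $\n$ and $\p$.

The group $H(\A)$ has the automorphic characters $\chi\circ\spin$, where $\chi$
is a quadratic Hecke character and $\spin$ is the spinor norm. It also has the
\emph{sign characters}, which are the products of $\det_v$ over finite sets of
places of even cardinality.

\subsection{\bf Cohomological representations.}\label{SS:coh}
Let $\PP$ be the set of irreducible automorphic representations $\pi$ of
$H(\A)$ such that $\pi_f^{K(\n)}\neq0$ and
$H^i(\mathfrak h,K_\infty;\pi_\infty)\neq0$. Only finitely many $\pi_\infty$
can occur. By Matsushima's formula, $b_i(Y(\n))$ is therefore within a constant
factor of
\begin{equation}\label{E:mats}
\sum_{\pi\in\PP}m(\pi)\cdot\dim\pi_f^{K(\n)},
\end{equation}
where $m(\pi)$ is the automorphic multiplicity.

If $\pi\in\PP$, its infinitesimal character at each real place is that of the
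trivial representation. We regard this as the multiset
\[ \Lambda=\{\pm(\tfrac m2-1),\dots,\pm1,0,0\}. \]
By \cite[Ch.~VI, \S4]{BW}, $\pi_{v_0}$ is the Langlands quotient of a
representation induced from the Levi subgroup $\R^\times\times\OO(n-1)$, in
which $\R^\times$ acts by
\begin{equation}\label{E:exp}
\sgn^\epsilon\cdot|-|^{(b-1)/2}\qquad\text{for some }\epsilon\in\{0,1\}.
\end{equation}

\subsection{\bf Arthur parameters.}
Let $G$ be a quasi-split symplectic or special orthogonal group. A parameter is
a formal sum $\psi=\boxplus_k\tau_k[d_k]$, where $\tau_k$ is a self-dual
cuspidal representation of $\GL_{a_k}(\A)$; we write $a_k=\dim\tau_k$. If $\psi$
is of orthogonal type, then $\tau_k$ is orthogonal for odd $d_k$ and symplectic
for even $d_k$. For even orthogonal $G$, local representations are taken up to
the outer automorphism.

At a finite place, the \emph{infinitesimal parameter} of a local Langlands or
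Arthur parameter is its pullback to the Weil group, embedded in each
$\operatorname{SL}_2$ by
$w\mapsto\operatorname{diag}(|w|^{1/2},|w|^{-1/2})$.

\begin{enumerate}
\item[(A1)] (\cite[Thms.~1.5.1, 1.5.2 and Prop.~8.3.2]{A2}) Each $\sigma$ in
the discrete spectrum has a parameter $\psi_\sigma$, determined by its Satake
parameters. Each $\sigma_v$ lies in the local packet of $\psi_\sigma$, which is
a finite multiset. The multiplicity of $\sigma$ is at most twice the product of
the local multiplicities. At a real place, the members of the packet have the
infinitesimal character of the parameter.

If $\psi=\tau[1]$, the local packets are $L$-packets. They contain generic
members, and a spherical member when $\tau_v$ is unramified. In this case,
every member of the global packet is cuspidal automorphic.

\item[(A2)] (\cite{M1,M2,Xu}) At a finite place, the packets are multiplicity
free, and all members have the infinitesimal parameter of $\psi_v$. In
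particular, their cardinality is bounded in terms of the rank of $G$. A family
of irreducible representations meets only finitely many Bernstein components if
and only if its parameters have only finitely many restrictions to inertia.

\item[(A3)] (\cite{LS,GV,O}) In large residue characteristic, an irreducible
representation has depth zero if and only if its parameter is tamely ramified.
\end{enumerate}

We also use the following results of Jacquet and Shalika \cite{JS}. Let $\tau$
be a unitary cuspidal representation of $\GL_a(\A)$. Its Satake eigenvalues
have absolute value strictly between $q^{-1/2}$ and $q^{1/2}$. Its partial
$L$-function does not vanish for real $s\geq1$. Finally, an isobaric sum is
determined by almost all of its Satake parameters.

\subsection{\bf Theta correspondence.}
Let $\omega$ be the Weil representation of $H\times\Sp_{2j}$. We write $\theta$
for the local theta lift, which is injective on the representations that occur
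(\cite{Ho,GT}), and $\Theta_j(\pi)$ for the global lift to $\Sp_{2j}$.

\begin{enumerate}
\item[(T1)] (\cite{Ku,Pz,Pa1}) The local correspondence is compatible with
cuspidal supports and infinitesimal characters. In particular, it takes
finitely many Bernstein components into finitely many. It preserves depth zero
in odd residue characteristic.

\item[(T2)] (\cite{R} and \cite[Ch.~5]{MVW}) For $v\notin S$, spherical
representations lift to spherical ones. Every spherical representation of
$H(F_v)$ occurs if $2j\geq m$, and every spherical representation of
$\Sp_{2j}(F_v)$ occurs if $2j+2\leq m$. If $\pi_v$ corresponds to $\sigma_v$,
their Satake parameters satisfy
\[ c(\sigma_v)=\chi_V\cdot\big(c(\pi_v)\oplus[2j+1-m]\big)
\quad\text{or}\quad c(\pi_v)=\chi_V\cdot c(\sigma_v)\oplus[m-2j-1] \]
in the two respective cases. Here
$[d]=\operatorname{diag}(q^{(d-1)/2},\dots,q^{-(d-1)/2})$. Globally, the first
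nonzero lift $\Theta_j(\pi)$ is cuspidal.

\item[(T3)] (\cite{SZ}) If $j(\pi_v)$ is the least $j$ for which $\pi_v$
occurs, then $j(\pi_v)+j(\pi_v\otimes\det)=m$.

\item[(T4)] (\cite{L3}) Suppose that $j>m$. If $\pi$ is an irreducible
automorphic representation of $H(\A)$, then
$\theta(\pi)=\otimes_v\theta(\pi_v)$ occurs in the discrete spectrum of
$\Sp_{2j}$ with multiplicity at least $m(\pi)$.

\item[(T5)] (\cite{Pa1,Pa2}) Let $\p\notin S$ and $G=\Sp_{2j}$. The space of
$K_\p^+$-fixed vectors in $\omega_\p$ is generated under $G(F_\p)$ by subspaces
$\Omega_0,\dots,\Omega_j$ with $\dim\Omega_k=q^{km}$. The subspace $\Omega_k$
is stable under $K_\p\times G_{x_k}$ and fixed by $K_\p^+\times G_{x_k}^+$,
for a vertex $x_k$ with $\overline G_{x_k}=\Sp_{2k}\times\Sp_{2j-2k}$.
\end{enumerate}
Here and below, $G_x$ is the parahoric subgroup attached to a vertex $x$ of the
building, $G_x^+$ is its pro-unipotent radical, and $\overline G_x$ is its
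reductive quotient. The spaces $\Omega_k$ are finite Weil representations.

\subsection{\bf Standard $L$-functions.}
As $V$ is anisotropic, every irreducible automorphic representation $\pi$ of
$H(\A)$ is cuspidal. Let $L(s,\pi)$ be its complete standard $L$-function,
defined by the doubling method \cite{LR}. The following statements are due in
this form to Yamana \cite{Y}, who built on the work of Kudla and Rallis
\cite{KR}; see also \cite[\S6 and \S11]{GQT}.

\begin{enumerate}
\item[(L1)] The local factors have no zeros, and are multiplicative with
respect to the Langlands classification.
\item[(L2)] The poles of $L(s,\pi)$ in $\operatorname{Re}(s)>1/2$ are simple.
\item[(L3)] If $L(s,\pi)$ has a pole at $s=m/2-j$, where $0\leq j<m/2$ is an
integer, then $\Theta_j(\pi\otimes\varsigma)\neq0$ for some sign character
$\varsigma$.
\end{enumerate}

\section{\bf Counting Lemmas}

In this section, we bound the number of cuspidal representations which have
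depth zero at the primes dividing $\n$.

\subsection{\bf Representations containing a given type.}
Let $G$ be a semisimple quasi-split symplectic or special orthogonal group over
$F$ of rank at most $m$, unramified outside $S$ and $\n$. Although $G$ may vary
with $\n$, there are finitely many possibilities for $G(F_v)$ when $v\in S$.
For each of them, fix a finite set of Bernstein components if $v$ is finite,
and a finite set of irreducible algebraic representations if $v$ is real.

\begin{Lem}\label{L:type}
For each $\p\mid\n$, let $x_\p$ be a vertex of the building of $G(F_\p)$, and
let $\rho_\p$ be an irreducible representation of
$G_{x_\p}/G_{x_\p}^+$. Consider the cuspidal representations $\sigma$ of
$G(\A)$ such that
\begin{itemize}
\item for real $v$, $\sigma_v$ has the infinitesimal character of one of the
given algebraic representations;
\item for finite $v\in S$, $\sigma_v$ lies in one of the given components;
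\item for $\p\mid\n$, $\sigma_\p$ contains $\rho_\p$;
\item for all other $v$, $\sigma_v$ is spherical.
\end{itemize}
Their number is
\[ \ll\prod_{\p\mid\n}\dim\rho_\p\cdot q_\p^{(\dim G-\dim\overline G_{x_\p})/2}. \]
\end{Lem}

\begin{proof}
Choose a neat level $K'_S$ under which every irreducible representation in the
given components has a nonzero fixed vector. Let $K'$ be the product of $K'_S$,
the groups $G_{x_\p}$ and the hyperspecial subgroups at the other finite places.
Let $Y'$ be the locally symmetric space of level $K'$, formed with the identity
component of a maximal compact subgroup at infinity. We may fix the algebraic
representation $E$.

By \cite{SR}, a unitary representation with the infinitesimal character of $E$
has nonzero relative Lie algebra cohomology with coefficients in $E^\vee$.
Cuspidal cohomology injects into ordinary cohomology \cite{Bo}. So the number
in question is at most
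\[ \dim H^*(Y',E^\vee\otimes\rho^\vee),\qquad\rho=\otimes_{\p\mid\n}\rho_\p. \]

By strong approximation and the spinor norm, $Y'$ has $\ll1$ components. Each is
finitely covered by a manifold $\Gamma\backslash X$, where $\Gamma$ comes from a
congruence subgroup of the simply connected cover of $G$. This subgroup has
bounded level at $S$, is parahoric of type $x_\p$ at $\p\mid\n$, and is
hyperspecial elsewhere. Prasad's volume formula \cite{Pr} gives
\[ \vol(\Gamma\backslash X)\ll\prod_{\p\mid\n}q_\p^{(\dim G-\dim\overline G_{x_\p})/2}. \]
(When $G$ is ramified at $\p$, the discriminant factor in that formula is
included in this exponent.)

By a theorem of Gelander \cite{Ge}, the non-compact arithmetic manifold
$\Gamma\backslash X$ is homotopy equivalent to a complex with
$O(\vol(\Gamma\backslash X))$ cells, the constant depending only on $X$. For the
split $\SO_4$, we take $\Gamma$ to be a product and apply this to each factor.
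The cohomology of a local system has dimension at most its rank times the
number of cells, and it injects into the cohomology of any finite cover. The
lemma follows.
\end{proof}

\subsection{\bf Self-dual representations.}
Put
\[ e(a)=a(a+2)/4. \]
This function is increasing, and $e(a)+e(a')\leq e(a+a')$.

\begin{Lem}\label{L:tau}
Let $a\leq m$. Consider the self-dual cuspidal representations $\tau$ of
$\GL_a(\A)$ such that
\begin{itemize}
\item for real $v$, the infinitesimal character of $\tau_v$ has entries of
absolute value at most $m$, which are distinct except that $0$ may occur twice,
and which lie in $\Z$ or $\frac12+\Z$ according as $\tau$ is orthogonal or
symplectic;
\item for finite $v\in S$, the restriction to inertia of the parameter of
$\tau_v$ lies in a fixed finite set;
\item $\tau$ is tamely ramified at $\p\mid\n$ and unramified at all other
places.
\end{itemize}
Their number is $\ll N^{e(a)}$.
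\end{Lem}

\begin{proof}
The central character of $\tau$ is quadratic, so we may fix it. This settles the
case $a=1$. If $a$ is odd, we may twist $\tau$ so as to make this character
trivial.

Suppose that $a=2$ and $\tau$ is orthogonal. Then $\tau$ comes from a character
of the norm one torus of a quadratic extension $F'/F$ of discriminant $O(N)$.
The class number of $F'$ is $O(N)$. So the number of such characters with the
prescribed infinitesimal character and ramification is
$\ll N\prod_{\p\mid\n}(q_\p+1)\ll N^2=N^{e(2)}$.

In the remaining cases, $\tau[1]$ is a parameter for a semisimple group $G$ as
in Lemma \ref{L:type}. By (A1), it is the parameter of a cuspidal representation
$\sigma$ which is spherical outside $S$ and $\n$. By our hypotheses and (A2),
$\sigma$ satisfies the conditions of Lemma \ref{L:type} at $S$. By (A3), each
$\sigma_\p$ has depth zero, so it contains some $\rho_\p$ at one of $O(1)$
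standard vertices $x$.

Let $\ell$ be the absolute rank of $G$. The group $\overline G_x(\F_q)$ has
$O(q^\ell)$ conjugacy classes, so the Cauchy--Schwarz inequality gives
\[ \sum_{\rho}\dim\rho=O\big(q^{(\ell+\dim\overline G_x)/2}\big). \]
Summing the bound of Lemma \ref{L:type} over all $(x_\p,\rho_\p)$, we obtain
$\ll N^{(\dim G+\ell)/2}$. This exponent is $\ell^2$ or $\ell^2+\ell$, where
$\ell=\lfloor a/2\rfloor$, and so is at most $e(a)$.
\end{proof}

\subsection{\bf A local bound.}

\begin{Lem}\label{L:local}
Let $\p\notin S$ and let $\pi_\p$ be an irreducible representation of
$H(F_\p)$. Then the $K_\p$-module $\pi_\p^{K_\p^+}$ has length $O(1)$ and
dimension $O(q^{m(m-2)/4})$.
\end{Lem}

\begin{proof}
We may replace $H$ by $\SO(V)$. Embed $\pi_\p$ in a representation
parabolically induced from a supercuspidal representation $\sigma$ of a Levi
subgroup $M$. By the Iwasawa decomposition, the $K_\p^+$-fixed vectors of the
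induced representation are obtained by Harish-Chandra induction from
$\sigma^{M\cap K_\p^+}$. By \cite{MP}, the latter is zero or an irreducible
cuspidal representation of $M(\F_q)$. The length is therefore at most the order
of the Weyl group.

Every irreducible representation of $\SO_m(\F_q)$ has dimension
$O(q^{m(m-2)/4})$, the exponent being the number of positive roots \cite{DL}.
This gives the second assertion.
\end{proof}

\section{\bf Parameters for the Orthogonal Group}\label{S:param}

The group $H$ is not quasi-split. We attach parameters to its representations
by lifting them to a large symplectic group. This device is due to Gan--Ichino
\cite{GI}, and was applied to even orthogonal groups by Chen--Zou \cite{CZ}.

\begin{Prop}\label{P:param}
Every irreducible automorphic representation $\pi$ of $H(\A)$ has a unique
parameter $\psi_\pi=\boxplus_k\tau_k[d_k]$ of orthogonal type and dimension $m$
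with the same Satake parameters almost everywhere. Its determinant is $\chi_V$.
Moreover:
\begin{enumerate}[(i)]
\item If $\pi\in\PP$, then $\psi_\pi$ has infinitesimal character $\Lambda$ at
every real place, and each $\tau_k$ satisfies the conditions of Lemma
\ref{L:tau}, for finite sets independent of $\n$.
\item For every $\psi$, one has
$\sum_{\pi\in\PP,\ \psi_\pi=\psi}m(\pi)\ll1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix an integer $R\geq m$ and put $j=R+m/2$. By (T4), $\theta(\pi)$ lies in the
discrete spectrum of $\Sp_{2j}$. Let $\Psi$ be its parameter, which has
dimension $2R+1+m$.

The Satake eigenvalues of the unitary representation $\pi_v$ have absolute
value at most $q^{m/2-1}$. Hence, by (T2), $\Psi$ has exactly one Satake
eigenvalue of absolute value $q^R$, and none larger. Let $\tau[d]$ be a summand
of $\Psi$ with $d$ maximal. The bound of Jacquet--Shalika gives $R<d/2$, so
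$d\geq2R+1$. Since $2(2R+1)>\dim\Psi$, the representation $\tau$ is a
character. Comparing the largest eigenvalues, we find that $d=2R+1$ and
$\tau=\chi_V$. Thus
\[ \Psi=\chi_V\otimes\big(\psi_\pi\boxplus[2R+1]\big) \]
for a parameter $\psi_\pi$ with the required Satake parameters. Its determinant
is $\chi_V$ because $\det\Psi=1$.

(i) The infinitesimal character is given by (T1). If $\tau_{k,v}$ has
infinitesimal character $\{\lambda\}$, then $\Lambda$ is the union over $k$ and
$\lambda$ of the strings
\[ \lambda+\tfrac{d_k-1}2,\ \lambda+\tfrac{d_k-3}2,\ \dots,\ \lambda-\tfrac{d_k-1}2. \]
This yields the condition at the real places. By (T1) and (T2),
$\theta(\pi_v)$ lies in finitely many Bernstein components for finite $v\in S$,
has depth zero for $v\mid\n$, and is spherical elsewhere. The other conditions
now follow from (A2) and (A3).

(ii) The map $\pi\mapsto\theta(\pi)$ is injective, and $\psi$ determines $\Psi$.
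By (T4) and (A1), the sum is at most twice the number of members of the global
packet of $\Psi$ which are spherical outside $S$ and $\n$, counted with
multiplicity. By (A2), a local packet has at most one spherical member, and has
$O(1)$ members at every finite place. At a real place, there are only finitely
many local parameters with the given infinitesimal character. This proves (ii).
\end{proof}

\section{\bf Proof of Theorem \ref{T:theta}}

Let $\pi\in\PP$ be ordinary. For a quadratic Hecke character $\chi$, put
$\pi_\chi=\pi\otimes(\chi\circ\spin)$. For a sufficiently large finite set of
places $T$, we have
\begin{equation}\label{E:L}
L^T(s,\pi_\chi)=\prod_k\ \prod_{l=0}^{d_k-1}
L^T\big(s-\tfrac{d_k-1}2+l,\ \tau_k\otimes\chi\big).
\end{equation}
Suppose that the first nonzero lift of $\pi_\chi\otimes\varsigma$ is to
$\Sp_{2j}$ with $j<m/2$, and let $\sigma$ be an irreducible summand of this
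lift. Then (T2) gives
\begin{equation}\label{E:rel}
\psi_\pi=(\chi\chi_V\otimes\psi_\sigma)\boxplus\chi[m-2j-1].
\end{equation}

\subsection{\bf Choice of a twist.}
We first remove the one central zero that can interfere.

\begin{Lem}\label{L:twist}
Let $\tau[d]$ be a summand of $\psi_\pi$ with $\dim\tau=2$ and $d$ even, and
let $\epsilon$ be as in (\ref{E:exp}). There is a quadratic character $\chi$
with $\chi_{v_0}=\sgn^\epsilon$ and $L(\frac12,\tau\otimes\chi)\neq0$.
\end{Lem}

\begin{proof}
The representation $\tau$ is symplectic, so it has trivial central character.
Its real components are generic and unitary, with infinitesimal characters in
$\frac12+\Z$. Hence they are discrete series.

By a theorem of Waldspurger \cite{W} (see also \cite{FH}), if a quadratic twist
of $\tau$ has root number $+1$, then there is a twist with nonzero central value
which agrees with it at any prescribed finite set of places. So it suffices to
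find $\chi$ with $\chi_{v_0}=\sgn^\epsilon$ and
$\varepsilon(\frac12,\tau\otimes\chi)=1$.

Take any $\chi_1$ with the right component at $v_0$. Let $\chi_2$ be a quadratic
character which is nontrivial at $v_1$, trivial at the other real places, and
trivial at the finite places where $\tau\otimes\chi_1$ is ramified. Twisting by
$\chi_2$ does not change the discrete series at $v_1$, and multiplies the root
number at each finite $v$ by $\chi_{2,v}(-1)$. The product of these signs is
$\chi_{2,v_1}(-1)=-1$. Hence one of $\chi_1$ and $\chi_1\chi_2$ has the required
property.
\end{proof}

\subsection{\bf The double pole.}
The next proposition is the key step.

\begin{Prop}\label{P:char}
The parameter $\psi_\pi$ has a summand $\chi[d]$, where $\chi$ is a quadratic
character and $d\geq b$.
\end{Prop}

\begin{proof}
Suppose not. A character is orthogonal, so it occurs with an odd $d_k$, and $b$
is odd. Since $\pi$ is ordinary, it follows that $d_k\leq b-2$ for all $k$, with
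the possible exception of one summand $\tau[b-1]$ with $\dim\tau=2$. Choose
$\chi$ with $\chi_{v_0}=\sgn^\epsilon$, taking it as in Lemma \ref{L:twist} if
this summand is present. Put
\[ s_1=\frac{b-1}2=\frac m2-(i+1)\geq1. \]

At $s=s_1$, each factor of (\ref{E:L}) is evaluated at a real point $\geq1$,
apart from the possible factor $L^T(\frac12,\tau\otimes\chi)$. Hence no factor
vanishes there. On the other hand, by (\ref{E:exp}) and (L1), the local factor
of $\pi_\chi$ at $v_0$ contains $\Gamma(\frac{s-s_1}2)$ and so has a pole at
$s_1$. As local factors have no zeros, $L(s,\pi_\chi)$ has a pole at $s_1$.

By (L3), the first nonzero lift of some $\pi_\chi\otimes\varsigma$ is to
$\Sp_{2j}$ with $j\leq i+1$. By (\ref{E:rel}), $\psi_\pi$ contains
$\chi[m-2j-1]$, and $m-2j-1\geq b-2$. Our assumption forces $m-2j-1=b-2$.

But then (\ref{E:L}) contains the factor $\zeta_F^T(s-\frac{b-3}2)$, which also
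has a pole at $s_1$. Thus $L(s,\pi_\chi)$ has a pole of order at least $2$ at
$s_1$. This contradicts (L2).
\end{proof}

\subsection{\bf Conclusion of proof.}\label{SS:concl}
Among the summands $\chi[d]$ of $\psi_\pi$ with $\chi$ a character, choose one
with $d$ maximal. By Proposition \ref{P:char}, $d\geq b$. Since $\pi$ is
ordinary, $d_k\leq d$ for all $k$.

At $s=(d+1)/2$, every factor of (\ref{E:L}) is therefore evaluated at a real
point $\geq1$, and one of them is $\zeta_F^T$ evaluated at $1$. So
$L(s,\pi_\chi)$ has a pole at
\[ s=\frac{d+1}2=\frac m2-j,\qquad\text{where}\quad j=\frac{m-1-d}2\leq i. \]
By (L3), $\Theta_j(\pi_\chi\otimes\varsigma)\neq0$ for some sign character
$\varsigma$. This proves Theorem \ref{T:theta}. For later use, we note that this
$\chi$ is unramified outside $S$ and $\n$, by Proposition \ref{P:param}(i).

\section{\bf Proof of Theorem \ref{T:main}: Upper Bound}

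We shall show that the ordinary and the exceptional representations each
contribute $\ll N^{im}$ to (\ref{E:mats}). By Bernstein's uniform admissibility
theorem at the places in $S$,
\begin{equation}\label{E:dim}
\dim\pi_f^{K(\n)}\ll\prod_{\p\mid\n}\dim\pi_\p^{K_\p^+}.
\end{equation}

\subsection{\bf The ordinary representations.}
As in \cite{CM}, we count theta lifts by means of the lattice model.

\begin{Prop}\label{P:ord}
The ordinary $\pi\in\PP$ contribute $\ll N^{im}$ to (\ref{E:mats}).
\end{Prop}

\begin{proof}
For each such $\pi$, choose $\pi'=\pi_\chi\otimes\varsigma$ as in
\S\ref{SS:concl}. Let $\sigma$ be an irreducible summand of its first nonzero
lift. This is a cuspidal representation of $G=\Sp_{2j}$ with $j\leq i$, and
$\sigma_v=\theta(\pi'_v)$ for all $v$. We may fix $j$.

We first check that $\sigma$ satisfies the hypotheses of Lemma \ref{L:type} away
from $\n$. At a real place, its infinitesimal character is
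$(\frac m2-1,\dots,\frac m2-j)$, which is regular and integral. At a finite
$v\in S$, there are finitely many possible twists, so $\sigma_v$ lies in finitely
many Bernstein components by (T1). At any other $v\nmid\n$, the representation
$\pi_{\chi,v}$ is spherical. Then (T2) and (T3) give
\[ j(\pi_{\chi,v}\otimes\det)=m-j(\pi_{\chi,v})\geq m/2>j. \]
Hence $\varsigma_v$ is trivial and $\sigma_v$ is spherical.

Now let $\p\mid\n$. A quadratic character is trivial on $K_\p^+$, so twisting
does not change the dimension of the fixed space. Let $\varrho$ be an
irreducible constituent of $(\pi'_\p)^{K_\p^+}$ of largest dimension. We have a
surjection
\[ \omega_\p^{K_\p^+}\longrightarrow\varrho\boxtimes\sigma_\p, \]
and by (T5) it is nonzero on some $\Omega_k$. So there is an irreducible
representation $\rho$ of $G_{x_k}/G_{x_k}^+$ which occurs in $\sigma_\p$ and is
such that $\varrho\boxtimes\rho$ occurs in $\Omega_k$. Let $M_k(\rho)$ be the
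multiplicity of $\rho$ in $\Omega_k$. Then $\dim\varrho\leq M_k(\rho)$, and the
bound on the length in Lemma \ref{L:local} gives
\[ \dim\pi_\p^{K_\p^+}=O(M_k(\rho)). \]

By (\ref{E:rel}), $\sigma$ and $\chi$ determine $\psi_\pi$. There are $\ll1$
choices of $\chi$. So, by Proposition \ref{P:param}(ii), the $\pi$ which give
rise to a given $\sigma$ have total multiplicity $\ll1$. Note also that
$\dim G-\dim\overline G_{x_k}=4k(j-k)$. By (\ref{E:dim}) and Lemma \ref{L:type}
(which is trivial if $j=0$), the contribution is
\[ \ll\prod_{\p\mid\n}\ \sum_{k=0}^j\ \sum_\rho
M_k(\rho)\cdot\dim\rho\cdot q_\p^{2k(j-k)}
=\prod_{\p\mid\n}\ \sum_{k=0}^jq_\p^{km+2k(j-k)}. \]
Since $2k\leq m$, each exponent is at most $jm\leq im$.
\end{proof}

\subsection{\bf The exceptional representations.}
For $\pi\in\PP$, set
\[ a=\sum_{\tau_k[d_k]\text{ long}}a_k
\qquad\text{and}\qquad
y=m-\sum_{\tau_k[d_k]\text{ long}}a_kd_k\ \geq0. \]

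\begin{Lem}\label{L:ineq}
If $\pi\in\PP$ is exceptional, then
\[ a(a+2)+y(y+2)\leq m(m-2b). \]
\end{Lem}

\begin{proof}
Recall that $b\geq3$ is odd. We consider four cases.

(a) Suppose that $a=2$. There is one long summand $\tau[d]$, and $d\geq b$
because $\pi$ is exceptional. Thus $m=2d+y$ and $y$ is even.

We claim that $y\neq0$. Otherwise $\psi_\pi=\tau[d]$, and $\tau$ has
infinitesimal character $\{\pm\frac{d-1}2\}$ at every real place. Being generic
and unitary, $\tau_v$ is then the same discrete series at all real $v$. So
$\det\psi_\pi=\chi_V$ has the same component at $v_0$ and $v_1$, contradicting
(\ref{E:disc}). Hence $y\geq2$ and
\[ m(m-2b)\geq(6+y)\,y\geq8+y(y+2). \]

(b) Suppose that $a=3$. There is one long summand $\tau[d]$. As $\tau$ is
orthogonal, $d$ is odd and so $d\geq b$. Hence
\[ m(m-2b)\geq(9+y)(3+y)\geq15+y(y+2). \]

(c) Suppose that $a\geq5$, or that $a=4$ and $y\geq1$. From $m\geq a(b-1)+y$, we
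get $m\geq2a+y$ and $m-2b\geq2a-6+y$. Hence
\[ m(m-2b)-a(a+2)-y(y+2)\geq a(3a-14)+(4a-8)\,y\geq0. \]

(d) Suppose that $a=4$ and $y=0$, so that $m\geq4(b-1)\geq8$. If $m=8$, then all
$d_k$ are equal to $2$. In that case $\det\psi_\pi=1$, contradicting
(\ref{E:disc}). So $m\geq10$, and
\[ m(m-2b)\geq m\big(\tfrac m2-2\big)\geq30>24.\qedhere \]
\end{proof}

\begin{Prop}\label{P:exc}
The exceptional $\pi\in\PP$ contribute $\ll N^{im}$ to (\ref{E:mats}).
\end{Prop}

\begin{proof}
There are finitely many possible lists $(a_k,d_k)$, so we may fix one. The
dimensions $a_k$ of the summands which are not long add up to at most $y$. By
Proposition \ref{P:param}(i) and Lemmas \ref{L:tau} and \ref{L:ineq}, the number
of parameters $\psi_\pi$ is
\[ \ll N^{\sum_ke(a_k)}\leq N^{e(a)+e(y)}\leq N^{m(m-2b)/4}. \]
By Proposition \ref{P:param}(ii), Lemma \ref{L:local} and (\ref{E:dim}), each of
them contributes $\ll N^{m(m-2)/4}$. Finally,
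\[ \frac{m(m-2b)}4+\frac{m(m-2)}4=\frac{m(m-1-b)}2=im.\qedhere \]
\end{proof}

Propositions \ref{P:ord} and \ref{P:exc} prove the upper bound in Theorem
\ref{T:main}.

\section{\bf Proof of Theorem \ref{T:main}: Lower Bound}

In this section, $G=\Sp_{2i}$. Betti numbers do not decrease in finite covers,
so it suffices to prove the lower bound for one $K$. We shall produce
$\gg N^{i^2+i}$ cuspidal representations of $G$, each of whose theta lifts has
a space of $K(\n)$-fixed vectors of dimension $\gg N^{i(m-i-1)}$.

\subsection{\bf Local theta lifts.}\label{SS:loc}
For real $v$, let $D_v$ be the discrete series of $G(F_v)$ of scalar weight
$m/2$, holomorphic or antiholomorphic according to the additive character. Its
infinitesimal character is
\[ \lambda=(\tfrac m2-1,\dots,\tfrac m2-i). \]
It embeds in the unitary Weil representation. For $v\neq v_0$, it is generated
by the Gaussian, and its lift is trivial. For $v=v_0$, the embedding is a theorem
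of Li \cite{L1}, who also showed that the lift is the unitary representation with
cohomology in degree $i$ (see also \cite{BMM}).

Thus $\pi_\infty=\otimes_{v\mid\infty}\theta(D_v)$ satisfies
$H^i(\mathfrak h,K_\infty^0;\pi_\infty)\neq0$. Every character of the abelian
group $K_\infty/K_\infty^0$ is the restriction of some
$(\chi\circ\spin)\cdot\varsigma$. We may therefore fix an automorphic quadratic
character $\eta$ of $H$ such that
\[ H^i(\mathfrak h,K_\infty;\pi_\infty\otimes\eta_\infty)\neq0. \]

For finite $v$, the inequality $m\geq2i+4$ shows that $V_v$ is the sum of $i$
hyperbolic planes and a space representing every element of $F_v^\times$. Hence
every regular nilpotent orbit of $G(F_v)$ lies in the image of the moment map.
By \cite{GZ}, every generic irreducible representation of $G(F_v)$ has a nonzero
lift to $H(F_v)$.

\subsection{\bf Nonvanishing of theta lifts.}

\begin{Prop}\label{P:nonv}
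Let $\sigma$ be a cuspidal representation of $G(\A)$ with parameter $\tau[1]$.
Suppose that $\sigma_v=D_v$ for real $v$, and that $\theta(\sigma_v)\neq0$ for
finite $v$. Then $\otimes_v\theta(\sigma_v)$ is an automorphic representation of
$H(\A)$.
\end{Prop}

\begin{proof}
We use the Rallis inner product formula; see \cite[\S11]{GQT} for $m\leq4i+2$
and \cite{L2} for larger $m$. As $V$ is anisotropic, it shows that the global
lift is nonzero provided that
\begin{enumerate}[(a)]
\item $L(\frac m2-i,\sigma\times\chi_V)\neq0$, and
\item for every $v$, the normalized doubling zeta integral is nonzero on the
Siegel--Weil sections attached to $V_v$.
\end{enumerate}
Condition (a) holds because the partial $L$-function is that of
$\tau\otimes\chi_V$, and $m/2-i\geq2$.

For finite $v$, condition (b) follows from $\theta(\sigma_v)\neq0$ by
\cite[\S11]{GQT}. If $m>4i+2$ it is automatic, since the Siegel--Weil sections
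then fill the degenerate principal series. For real $v$, the local $L$-value is
finite, and the zeta integral is the convergent pairing of a matrix coefficient
of $\omega_v$ with one of $D_v$. It is nonzero because $D_v$ embeds in the
unitary Weil representation \cite{L1}.

The global lift is semisimple, as $H(F)\backslash H(\A)$ is compact. By Howe
duality, its irreducible summands are isomorphic to
$\otimes_v\theta(\sigma_v)$.
\end{proof}

\subsection{\bf Construction of parameters.}
Fix three finite places $w$, $u$ and $\p_0$ of large norm. We enlarge $S$ so
that it contains them, as well as the places where $\eta$ is ramified.

We call a tuple $\mu=(\mu_1,\dots,\mu_i)$ of characters of $\F_q^\times$
\emph{regular} if the $2i$ characters $\mu_k^{\pm1}$ are distinct. There are at
least $(q-1-2i)^i$ regular tuples. Each defines a character of the Iwahori
subgroup $I_\p\subset G(F_\p)$. An irreducible representation which contains this
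character is a constituent of a principal series induced from an extension of
$\mu$ to the torus \cite{MP}. By regularity, that principal series is
irreducible.

The next lemma is a standard application of the simple trace formula, in the
manner of Gross \cite{Gr}.

\begin{Lem}\label{L:many}
There is an open compact subgroup $K'_u\subset G(F_u)$ with the following
property. There are $\gg N^{i^2+i}$ cuspidal representations $\tau$ of
$\GL_{2i+1}(\A)$ such that $\tau[1]$ is the parameter of a discrete automorphic
representation $\sigma$ of $G(\A)$ which
\begin{itemize}
\item has infinitesimal character $\lambda$ at the real places;
\item is Steinberg at $w$ and has a nonzero $K'_u$-fixed vector;
\item contains a regular character of $I_\p$ for each $\p\mid\n\p_0$;
\item is spherical at all other places.
\end{itemize}
\end{Lem}

\begin{proof}
Fix a regular tuple $\mu_\p$ for each $\p\mid\n\p_0$, and define
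$f=\otimes f_v$ as follows. For real $v$, let $f_v$ be the Euler--Poincar\'e
function of the algebraic representation with infinitesimal character
$\lambda$. Let $f_w$ be Kottwitz's Euler--Poincar\'e function \cite{Ko}. At
the other places, take the idempotents of $K'_u$, of $(I_\p,\mu_\p)$ and of the
hyperspecial subgroups.

Euler--Poincar\'e functions have vanishing orbital integrals off the elliptic
semisimple classes. So the simple trace formula \cite[\S7]{A1} expresses the
trace of $f$ on the discrete spectrum as a sum over semisimple classes
$\gamma\in G(F)$. A class which contributes lies in a compact subgroup at every
place, so its eigenvalues are roots of unity. If $K'_u$ is small enough, this
forces $\gamma=1$. Hence
\[ \Big|\sum_\sigma m(\sigma)\operatorname{tr}\sigma(f)\Big|
=c\prod_{\p\mid\n}[G(\mathcal O_\p):I_\p]\geq c\,N^{i^2}, \]
with $c>0$ independent of $\n$ and the $\mu_\p$.

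Suppose that $\operatorname{tr}\sigma(f)\neq0$. Then $\sigma$ is nontrivial,
because of its component at $\p_0$. By strong approximation, none of its local
components is trivial. The only nontrivial unitary representation on which $f_w$
has nonzero trace is the Steinberg representation \cite{Ko}. So $\sigma$ has all
the listed properties.

We claim that $\psi_\sigma=\tau[1]$. By (A2), its infinitesimal parameter at $w$
is the sum of the characters $|-|^l$ with $-i\leq l\leq i$. The component at $w$
of each cuspidal constituent of $\psi_\sigma$ is generic and unitary. So each
irreducible summand of $\psi_{\sigma,w}$ has the form
$|-|^t\boxtimes[a]\boxtimes[d]$ with $|t|<1/2$. Integrality of the exponents
forces $t=0$ and $a\equiv d\bmod2$. Such a summand contains the exponent $0$
with multiplicity $\min(a,d)$. So there is only one summand, and $a=1$ or $d=1$.
If $a=1$, then $\psi_\sigma=[2i+1]$ and almost all $\sigma_v$ are trivial, which
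we have excluded. This proves the claim.

We have $|\operatorname{tr}\sigma(f)|\ll1$. By (A1) and (A2), each $\tau$
therefore contributes $\ll1$ to the sum. So there are $\gg N^{i^2}$
representations $\tau$ for each choice of $(\mu_\p)$. There are $\gg N^i$ such
choices, and $\tau$ determines each $\mu_\p$ up to the Weyl group. The lemma
follows.
\end{proof}

\subsection{\bf Conclusion of proof.}
Let $\tau$ and $\sigma$ be as in Lemma \ref{L:many}. For real $v$, the
representation $\tau_v$ is generic and unitary, with regular integral
infinitesimal character. Its packet therefore consists of the discrete series
with infinitesimal character $\lambda$.

We replace $\sigma_v$ by $D_v$ at the real places, and by a generic member of its
packet at the finite places of $S$. By (A1), the resulting representation
$\sigma'$ is again cuspidal automorphic. All its finite components have nonzero
theta lifts, by \S\ref{SS:loc} and (T2). By Proposition \ref{P:nonv},
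\[ \pi=\eta\otimes\big(\otimes_v\theta(\sigma'_v)\big) \]
is automorphic, and it has cohomology in degree $i$. By (T2), it is spherical
outside $S$ and $\n$, and distinct $\tau$ give distinct $\pi$.

For finite $v\in S$, (A2) and (T1) show that $\pi_v$ lies in a finite set of
Bernstein components which does not depend on $\n$ or $\tau$. We choose $K_S$ so
small that all irreducible representations in these components have nonzero
fixed vectors.

It remains to consider $\p\mid\n$. Let $Q$ be the parabolic subgroup of $\SO(V)$
over $\mathcal O_\p$ with Levi factor $\GL_1^i\times\SO_{m-2i}$. By Kudla's
theorem on cuspidal supports \cite{Ku}, the restriction of $\pi_\p$ to
$\SO(V)(F_\p)$ contains a constituent of a principal series whose inducing
character is $(\mu_1,\dots,\mu_i,1)$ on the maximal compact subgroup of the
torus. By \cite{MP}, $\pi_\p^{K_\p^+}$ therefore contains a constituent of the
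corresponding principal series of $\SO_m(\F_q)$.

Since $\mu$ is regular, the stabilizer of this character in the Weyl group lies
in the Weyl group of $\SO_{m-2i}$. By Mackey's formula, every constituent of the
finite principal series is then induced from $Q(\F_q)$. Hence
\[ \dim\pi_\p^{K_\p^+}\geq[\SO_m(\F_q):Q(\F_q)]\geq q^{i(m-i-1)}. \]
Summing over $\tau$ in (\ref{E:mats}), we obtain
\[ b_i(Y(\n))\gg N^{i^2+i}\cdot N^{i(m-i-1)}=N^{im}. \]
As $m=n+1$, this completes the proof of Theorem \ref{T:main}.

\end{document}
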